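\documentclass[12pt,notitlepage]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\mz}{\mathbb Z}
\newcommand{\mr}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{mytheo}{Theorem}[section]
\newtheorem{myprop}[mytheo]{Proposition}
\newtheorem{mycoro}[mytheo]{Corollary}
\newtheorem{mylemma}[mytheo]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{The second moment of $GL_n\times GL_m$ $L$-functions on the critical line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\geq5$ and $2m<n$, we bound the second moment on the critical line of the $L$-function attached to fixed cusp forms on $GL_n$ and $GL_m$. The exponent is smaller than the trivial one by $m(n-4)/(6n-4)$. This saving tends to $1/6$ for standard $L$-functions, and it is unbounded for Rankin--Selberg $L$-functions. Consequences include subconvexity in the $t$-aspect, an error term in a higher rank Rankin--Selberg problem, and cancellation in averages of $GL_n$ shifted convolution sums past the convexity range.
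\end{abstract}

\maketitle

\section{Introduction}
\subsection{Statement of results}
Let $\pi$ and $\tau$ be cuspidal automorphic representations of $PGL_n$ and $PGL_m$ over $\mathbb Q$, unramified at every prime. Hecke--Maass cusp forms for $SL_n(\mz)$ and $SL_m(\mz)$ give examples. If $m=1$ then $\tau$ is trivial, and $L(\pi\times\tau,s)$ is the standard $L$-function of $\pi$. Write
\[
 L(\pi\times\tau,s)=\sum_{\ell\geq1}\frac{\lambda_{\pi\times\tau}(\ell)}{\ell^s},
 \qquad
 \kappa=\kappa_{n,m}=\frac{nm}{2}-\frac{m(n-4)}{6n-4}.
\]

\begin{mytheo}\label{thm:main}
Suppose that $n\geq5$ and $1\leq m<n/2$. For $T\geq1$ and $\varepsilon>0$,
\begin{equation}\label{eq:main}
 \int_{-T}^{T}|L(\pi\times\tau,1/2+it)|^2\,dt\ll_{\pi,\tau,\varepsilon}T^{\kappa+\varepsilon}.
\end{equation}
\end{mytheo}

No form of the Ramanujan conjecture is assumed. The conductor has size $T^{nm}$, so the benchmark set by the mean value theorem for Dirichlet polynomials is the exponent $nm/2$.

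The closest earlier result is that of Dasgupta, Leung, and Young \cite{DLY}. Following work of Aggarwal, Leung, and Munshi \cite{ALM} and of Pal \cite{Pal}, they proved for $n=3$ that
\begin{equation}\label{eq:DLY}
 \int_{-T}^{T}|L(\pi,1/2+it)|^2\,dt\ll T^{\frac32-\frac16+\varepsilon}.
\end{equation}
Their argument uses the fact that Voronoi summation shortens the sums produced by the delta method, which fails in higher degree. Molla \cite[\S1]{Molla} discusses the resulting open problem for $n\geq4$.

The case $m=1$ of Theorem \ref{thm:main} shows that the saving $1/6$ in \eqref{eq:DLY} is asymptotically available as $n\to\infty$. Taking $n=2m+1$ gives $L$-functions of degree $d=nm$ for which the saving in the exponent is $\asymp\sqrt d$. On the other hand, the theorem says nothing for $n\leq4$ or for $n/2\leq m\leq n$, and it is far from the conjectured bound $T^{1+\varepsilon}$.

The second moment controls averages of shifted convolution sums.

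\begin{mytheo}\label{thm:shifted}
Let $\pi,\pi'$ be as above on $PGL_n$, with $n\geq5$, and fix a smooth function $\Omega$ of compact support on $(0,\infty)^2$. For $1\leq H\leq N$,
\[
 \sum_{\ell,k}\lambda_\pi(\ell)\lambda_{\pi'}(\ell+k)\,\Omega\Big(\frac\ell N,\frac kH\Big)\ll H\Big(\frac NH\Big)^{\kappa_{n,1}+\varepsilon}.
\]
\end{mytheo}

This saves a power over the trivial bound $NH$ once $H\geq N^{1-1/\kappa_{n,1}+\varepsilon}$. Molla \cite[Theorem 1]{Molla} reached $H\geq N^{1-2/n+\varepsilon}$, and pointed out that any further progress implies subconvexity. Theorem \ref{thm:main} gives the following pointwise bound.

\begin{mycoro}\label{coro:sub}
Under the hypotheses of Theorem \ref{thm:main},
\[
 L(\pi\times\tau,1/2+it)\ll_{\pi,\tau,\varepsilon}(1+|t|)^{\frac{nm}4-\frac{m(n-4)}{12n-8}+\varepsilon}.
\]
\end{mycoro}

For $m=1$ and general $n$, subconvexity is a theorem of Nelson \cite[Theorem 1.1]{Ne2}. His saving in the exponent of $t$ is asymptotic to $1/(6n^4)$, while that of Corollary \ref{coro:sub} tends to $1/12$. For $m\geq2$, the $t$-aspect bounds we know of in the literature concern small rank, such as $GL_3\times GL_2$ \cite{Munshi}, or $L$-functions attached to unitary groups $U_{n+1}\times U_n$ \cite{Ne1}.

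The classical Rankin--Selberg problem concerns the coefficients of $\zeta(s)L(\mathrm{sym}^2g,s)$. Its higher rank analogue is our last application.

\begin{mycoro}\label{coro:RS}
Assume in addition that $\lambda_{\pi\times\tau}(\ell)\ll\ell^\varepsilon$. Then
\[
 \sum_{k\ell\leq x}\lambda_{\pi\times\tau}(\ell)=L(\pi\times\tau,1)\,x+O\big(x^{\frac\kappa{\kappa+1}+\varepsilon}\big).
\]
\end{mycoro}

Landau's method (see \cite{FI}) gives this with $nm/2$ in place of $\kappa$. The extra assumption holds when $\pi$ and $\tau$ are symmetric power lifts of holomorphic cusp forms of level one \cite{NT}.

\subsection{Notations}
Implied constants may depend on $\pi$, $\tau$ and $\varepsilon$, and the value of $\varepsilon$ varies from line to line. The letter $c$ denotes positive constants independent of $T$. We write $e(y)=e^{2\pi iy}$, and $\EE$ denotes an average.

Let $G=GL_n(\mr)$, $\Gamma=GL_n(\mz)$ and $[G]=\Gamma\bs G/\mr^\times$. The standard column vectors are $e_1,\dots,e_n$, and the elementary matrices are $E_{jk}$. We use the following subgroups of $G$:
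\begin{itemize}
\item $U$ is the upper unitriangular group;
\item $B$ is the lower triangular group with positive diagonal;
\item $P$ is the group of matrices with last row $e_n^\top$;
\item $M=GL_m(\mr)$ is the upper left block, $\Gamma_M=\Gamma\cap M$, and $U_M=U\cap M$;
\item $V\subset U$ is the unipotent radical of the parabolic of type $(m+1,1,\dots,1)$;
\item $Q$ is the subgroup of $P$ fixing $e_{m+1}$, and $\Gamma_Q=\Gamma\cap Q$.
\end{itemize}
The groups $P$ and $B$ carry right Haar measures. Put
\[
 \xi=\sum_{j<n}E_{j+1,j},\qquad \sigma(u)=\tr(\xi u),\qquad\psi(u)=e(\sigma(u))\quad(u\in U),
\]
and let $\mathbf n(\alpha)=1+\sum_{j\leq m}\alpha_jE_{j,m+1}$ for $\alpha\in\mr^m$. To $g\in G$ we attach a row vector and a column vector,
\[
 x(g)=e_n^\top g,\qquad w(g)=g^{-1}e_{m+1}.
\]
The pair $(x(g),w(g))$ determines, and is determined by, the coset $Qg$.

We identify $\pi$ with its space of smooth vectors in $L^2([G])$, and set
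\[
 W_f(g)=\int_{U(\mz)\bs U}f(ug)\overline{\psi(u)}\,du .
\]
The same conventions apply to $\tau$ and its contragredient $\tilde\tau$.

\subsection{Outline of the Proof}
This subsection is informal. Consider a Dirichlet polynomial for $\pi\times\tau$ of the critical length $N=T^{nm/2}$. By duality, its $L^2$ norm is the pairing of a vector $f\in\pi$ with a function $\Theta$ on $\Gamma_Q\bs G$ built from $\tau$.

We take $f$ microlocalized at the nilpotent matrix $R\xi$, in the sense of Nelson and Venkatesh \cite{NV}. Vectors of this kind also occur in \cite{Ne2}. Here, however, the frequency $R$ is much smaller than $T$. It is slightly below $T^{m/(n-1)}$, and we write
\[
 N=X^nR^{n(n-1)/2}.
\]

The function $\Theta$ is concentrated on a small set. After normalization, $x(g)$ and $w(g)$ are lattice vectors of length $X$, and the direction of $w(g)$ is determined by that of $x(g)$ to within $R^{-1/2}$. Suppose that this set maps to $[G]$ with multiplicity $\nu$. Then Cauchy's inequality bounds the second moment by $\nu R^{n(n-1)/2}$. Bounds for periods by such thickening arguments are familiar from Bernstein and Reznikov \cite{BR}. There are $X^n$ choices for the vector $x$, and the trivial estimate $\nu\leq X^n$ returns the bound $N$.

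For an individual lattice the multiplicity can be large. However, $|\Theta|$ is essentially invariant under a group of upper triangular Toeplitz matrices $h$, so we may average the multiplicity over $h$. This step is analogous to the averaging over a stabilizer in the volume bounds of Nelson \cite{Ne1}, Marshall \cite{Marshall}, and Hu and Nelson \cite{HN}. Those works combine a saving from transversality with an amplifier. We use no amplifier, and we need transversality in about $n/2$ directions at once.

The relevant derivative is a B\'ezout matrix, and it has two minors whose product has a squarefree leading monomial. With $R=X^6$, this leads to an average multiplicity $O(X^{4+\varepsilon})$. The saving is thus $X^{n-4}$, and $X=T^{m/(6n-4)}$.

\section{Preliminaries and background}

\subsection{The Kirillov model}
Restricting $W_f$ to $P$ is injective on $\pi$, and
\begin{equation}\label{eq:kirillov}
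 \|f\|^2=c\int_{U\bs P}|W_f(p)|^2\,dp;
\end{equation}
see \cite{JS}. By \cite[Proposition 5]{Jacquet}, every smooth left $(U,\psi)$-equivariant function on $P$ with compact support modulo $U$ is the restriction of some $W_f$. The closed graph theorem shows that $f$ depends continuously on this function. The same facts hold for $\tilde\tau$.

Fix $f_0\in\pi$ such that $W_0=W_{f_0}$ has compact support on $U\bs P$ and $W_0(1)=1$.

\begin{mylemma}\label{lem:coefficient}
For $Y\geq1$ we have $\int_{u\in U,\ \|u\|\leq Y}|\langle\pi(u)f_0,f_0\rangle|\,du\ll Y^\varepsilon$.
\end{mylemma}

\begin{proof}
Since $U\subset P$, formula \eqref{eq:kirillov} shows that the matrix coefficient depends only on $W_0|_P$. The result of \cite{Jacquet} is local, so this function also represents a smooth vector in a spherical unitary principal series. Such a vector is bounded in the compact model. Hence the matrix coefficient is $O(\Xi(u))$, with $\Xi$ the Harish-Chandra function. Finally, $\int_U\Xi(u)\log(2+\|u\|)^{-A}du$ converges for large $A$ \cite[Proposition 1.5.1]{BP}.
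\end{proof}

\subsection{Rankin--Selberg integrals}
For a left $V(\mz)$-invariant function $F$, put
\[
 F_\psi(g)=\int_{V(\mz)\bs V}F(vg)\overline{\psi(v)}\,dv .
\]
We use two standard unfoldings, for which see \cite{Cogdell}. First, if $f\in\pi$, $\varphi\in\tilde\tau$, and $\mathrm{Re}(s)$ is large, then
\begin{multline}\label{eq:JPSS}
 \int_{\Gamma_M\bs M}f_\psi(yg)\overline{\varphi(y)}\,|\det y|^{s-\frac{n-m}2}\,dy\\
 =c\,L(\pi\times\tau,s)\int_{U_M\bs M}W_f(yg)\overline{W_\varphi(y)}\,|\det y|^{s-\frac{n-m}2}\,dy.
\end{multline}
Second, define $b_\pi(\ell)\geq0$ by $\sum_\ell b_\pi(\ell)\ell^{-s}=L(\pi\times\tilde\pi,s)/\zeta(ns)$. For measurable $\Phi\geq0$,
\begin{equation}\label{eq:parseval}
 \int_{P(\mz)\bs P}|f(p)|^2\,\Phi(|\det p|)\,dp
 =c\sum_\ell\frac{b_\pi(\ell)}{\ell}\int_{U\bs P}|W_f(p)|^2\,\Phi\Big(\frac{|\det p|}{\ell}\Big)\,dp.
\end{equation}

\subsection{Average bounds on Fourier coefficients}
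We have
\begin{equation}\label{eq:average}
 \sum_{\ell\leq y}b_\pi(\ell)\leq\sum_{\ell\leq y}\lambda_{\pi\times\tilde\pi}(\ell)\ll y,
 \qquad
 |\lambda_{\pi\times\tau}(\ell)|^2\leq\lambda_{\pi\times\tilde\pi}(\ell)\lambda_{\tau\times\tilde\tau}(\ell).
\end{equation}
The last inequality is Cauchy's inequality, applied to the expansion of these coefficients in Schur polynomials.

\subsection{Mass in the cusp}
Let $\mu_1(g)\leq\dots\leq\mu_n(g)$ be the successive minima of the unimodular lattice $\Lambda_g=|\det g|^{-1/n}\mz^ng$. Put
\[
 \fa(g)=\prod_j\max(1,\mu_j^{-1})\asymp\prod_j\max(1,\mu_j).
\]
The minima of the dual lattice are $\mu_j^*\asymp1/\mu_{n+1-j}$. Therefore
\begin{equation}\label{eq:ball}
 \text{every ball of radius $1$ contains $O(\fa(g))$ points of $\Lambda_g$ and of its dual.}
\end{equation}

\begin{mylemma}\label{lem:cusp}
Uniformly for $f\in\pi$ and $Y\geq2$,
\[
 \int_{g\in[G],\ \mu_1(g)\geq1/Y}|f(g)|^2\fa(g)^2\,dg\ll\|f\|^2\log Y.
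\]
\end{mylemma}

\begin{proof}
If $\mu_1(g)\leq y$, then $|e_n^\top\gamma g|\leq y|\det g|^{1/n}$ for some $\gamma\in P(\mz)\bs\Gamma$. Unfolding, and then using \eqref{eq:parseval}, \eqref{eq:average} and \eqref{eq:kirillov}, we find
\begin{align*}
 \int_{\mu_1\leq y}|f|^2
 &\ll\int_{O(n)}\int_{\substack{P(\mz)\bs P\\|\det p|\geq y^{-n}}}|f(pk)|^2\frac{dp\,dk}{|\det p|}\\
 &=c\int_{O(n)}\int_{U\bs P}|W_f(pk)|^2\sum_{\ell\leq y^n|\det p|}b_\pi(\ell)\,\frac{dp\,dk}{|\det p|}
 \ll y^n\|f\|^2.
\end{align*}
The same argument for $\tilde\pi$ gives this bound with $\mu_1^*$ in place of $\mu_1$.

One of the two products describing $\fa$ has at most $n/2$ factors exceeding $1$. Hence $\fa^2\ll\mu_1^{-n}+(\mu_1^*)^{-n}$. On the region of integration, $\mu_1$ and $\mu_1^*$ range over $O(\log Y)$ dyadic intervals, and the lemma follows.
\end{proof}

\subsection{A Bessel inequality}

\begin{mylemma}\label{lem:bessel}
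The map $F\mapsto F_\psi$ from $L^2(\Gamma_Q\bs G)$ to $L^2(\Gamma_MV(\mz)\bs G)$ has norm at most $1$.
\end{mylemma}

\begin{proof}
For $m+1\leq j\leq n$, let $Q_j'\subset GL_j$ be the stabilizer of $e_{m+1}$. Let $Q_j\subset Q_j'$ consist of the elements with last row $e_j^\top$. Then $Q_n=Q$, $Q_{m+1}=M$, and $Q_{j+1}=Q_j'\ltimes\mr^j$. Let $V_j$ be the unipotent radical of type $(j,1,\dots,1)$, and let $F_j$ be the Fourier coefficient of $F$ along $(V_j,\psi)$. We regard $F_j$ as a function on $Q_j(\mz)V_j(\mz)\bs G$.

Expand $F_{j+1}$ in a Fourier series along $\mz^j\bs\mr^j$. For $\gamma\in Q_j'(\mz)$, the coefficient at the frequency $e_j^\top\gamma$ is $F_j(\gamma g)$. Distinct cosets in $Q_j(\mz)\bs Q_j'(\mz)$ give distinct frequencies. Bessel's inequality and unfolding give $\|F_j\|\leq\|F_{j+1}\|$. Since $F_n=F$ and $F_{m+1}=F_\psi$, we are done.
\end{proof}

We write $\mathcal P$ for the adjoint of this map. It has norm at most $1$, and it commutes with multiplication by functions of $x(g)$, $w(g)$ and $|\det g|$.

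\subsection{An elementary estimate}

\begin{mylemma}\label{lem:monomial}
Let $\Delta\in\mr[z_1,\dots,z_k]$ be nonzero. Suppose that its leading monomial, for the lexicographic order with $z_k>\dots>z_1$, is squarefree. Then $|\Delta|^{-s}$ is locally integrable for $0<s<1$.
\end{mylemma}

\begin{proof}
Either $\Delta$ is independent of $z_k$, or $\Delta=\Delta_1z_k+\Delta_0$, where $\Delta_0$ and $\Delta_1$ are independent of $z_k$ and $\Delta_1$ satisfies the same hypothesis. In the second case the integral of $|\Delta|^{-s}$ over a bounded interval in $z_k$ is $O(|\Delta_1|^{-s})$. Now use induction on $k$.
\end{proof}

\section{Initial setup}

\subsection{Approximate functional equation and dissection}
Let $T$ be large. Define
\begin{equation}\label{eq:parameters}
 Z=T^{\frac m{3n-2}},\qquad R=Z^3,\qquad a=\diag(R^{n-1},\dots,R,1),\qquad D=\det a=R^{\frac{n(n-1)}2}.
\end{equation}
Then
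\begin{equation}\label{eq:relations}
 T^m=ZR^{n-1},\qquad T^{nm/2}=DZ^{n/2},\qquad T^\kappa=DZ^2,\qquad R^2\leq T.
\end{equation}
The last relation holds because $2m\leq n-1$.

For a fixed smooth function $\Omega$ supported in $[1,2]$, let
\[
 S_\Omega(t)=\sum_\ell\frac{\lambda_{\pi\times\tau}(\ell)}{\ell^{1/2+it}}\,\Omega\Big(\frac\ell N\Big),
 \qquad I(T,N)=\int_T^{2T}|S_\Omega(t)|^2\,dt.
\]
Negative $t$ are handled by passing to contragredients. By the approximate functional equation \cite[Theorem 5.3]{IK} and a partition of unity, Theorem \ref{thm:main} reduces to
\begin{equation}\label{eq:goal}
 I(T,N)\ll DZ^2T^\varepsilon\qquad\text{for }N\leq T^{nm/2+\varepsilon}.
\end{equation}

Short sums are easy. Insert a majorant in $t$ whose Fourier transform has compact support, and expand the square. With \eqref{eq:average} and the AM-GM inequality, this gives
\[
 I(T,N)\ll\frac TN\sum_{\ell_1\asymp N}\lambda_{\pi\times\tilde\pi}(\ell_1)\sum_{\ell_2=\ell_1+O(N/T)}\lambda_{\tau\times\tilde\tau}(\ell_2).
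\]
Smooth the inner sum, apply Mellin inversion, and move the contour to $\mathrm{Re}(s)=\varepsilon$. The convexity bound shows that the inner sum is $\ll N/T+T^{m^2/2+\varepsilon}$. Thus $I(T,N)\ll N+T^{1+m^2/2+\varepsilon}$. Under our hypotheses $1+m^2/2\leq nm/2-m/6\leq\kappa$, so \eqref{eq:goal} holds for $N\leq D$.

From now on we may therefore write
\begin{equation}\label{eq:X}
 N=DX^n,\qquad 1\leq X\leq Z^{1/2}T^\varepsilon.
\end{equation}

\subsection{The test vector}
Let $\rho=R^{-1/2}T^{-\varepsilon_0}$, where $\varepsilon_0>0$ is fixed and small in terms of $\varepsilon$ and $n$. Then $\rho\geq1/R\geq R/T$. Let $U(\rho)$ and $B(\rho)$ consist of the elements of $U$ and $B$ within distance $\rho$ of the identity. Let $J=\prod_{j<k}R^{k-j}$, which is the Jacobian of $u\mapsto aua^{-1}$ on $U$. Define
\[
 f(g)=\EE_{u\in U(\rho)}\,e(-R\sigma(u))\,f_0(gua^{-1}).
\]

\begin{mylemma}\label{lem:fnorm}
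We have $\int_{[G]}|f|^2\fa^2\ll T^\varepsilon J^{-1}\rho^{-n(n-1)/2}$.
\end{mylemma}

\begin{proof}
By Lemma \ref{lem:coefficient},
\[
 \|f\|^2\leq\EE_{u,u'}|\langle\pi(au'^{-1}ua^{-1})f_0,f_0\rangle|\ll T^\varepsilon J^{-1}\rho^{-n(n-1)/2}.
\]
Apply Lemma \ref{lem:cusp} with $Y$ a large power of $T$. The region $\mu_1<1/Y$ is negligible, because $f_0$ decays rapidly and has only been translated by elements of size $T^{O(1)}$.
\end{proof}

We shall translate $f$ by the upper and lower triangular Toeplitz matrices
\begin{equation}\label{eq:toeplitz}
 h=1+\sum_{j=2}^{n-1}h_j(\xi^\top)^j,\qquad z=\sum_{j=0}^{n-1}z_j\xi^j.
\end{equation}
The invertible matrices of each type form an abelian group. The symbols $\EE_h$ and $\EE_z$ denote averages over fixed, sufficiently small balls about the identity. For $b\in B$ put $\mathbf v(b)=b_{11}b^{-1}e_1$, a column vector with first entry $1$.

\begin{mylemma}\label{lem:whittaker}
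There are a bounded row vector $\eta_h$ with first entry $0$ and a bounded column vector $\vartheta_h$, depending smoothly on $h$, such that for $b\in B(\rho)$,
\[
 W_f(abhz)=e\big(R\eta_h\mathbf v(b)+Re_n^\top(b-1)\vartheta_h\big)+O(T^{-2\varepsilon_0}).
\]
\end{mylemma}

\begin{proof}
Extend $\sigma$ to the open set $UB$ by $\sigma(ub)=\sigma(u)$. Then $\sigma(1+Y)=\tr(\xi Y)+O(\|Y\|^2)$ for small matrices $Y$.

For $u\in U(\rho)$, write $bhzu=u'b'$ with $u'\in U$ and $b'\in B$. Then $b'=z+O(\rho)$, so $ab'a^{-1}=z_0+O(\rho)$. As the center acts trivially,
\[
 W_0(abhzua^{-1})=e(R\sigma(bhzu))+O(\rho).
\]
We have $bhzu=h(h^{-1}bh)(zuz^{-1})z$ and $\sigma(h)=0$, and $z$ commutes with $\xi$. Therefore
\[
 \sigma(bhzu)=\tr\big(h\xi h^{-1}(b-1)\big)+\sigma(u)+O(\rho^2).
\]
The identity $[(\xi^\top)^j,\xi]=E_{1j}-E_{n-j+1,n}$ shows that
\[
 h\xi h^{-1}=\xi-e_1\eta_h+\vartheta_he_n^\top,
\]
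where $\eta_h=-\sum_{j\geq2}h_je_j^\top h^{-1}$ has first entry $0$. Finally, $\tr(\xi(b-1))=0$ and $-\eta_h(b-1)e_1=\eta_h\mathbf v(b)+O(\rho^2)$. Averaging over $u$ proves the lemma, since $R\rho^2=T^{-2\varepsilon_0}$.
\end{proof}

\section{Period formulas}

\subsection{Result statement}
Let $C=(8\pi)^m$. Let $\mathcal E\subset\Gamma_Q\bs G$ be the set defined by
\begin{equation}\label{eq:E}
\begin{gathered}
 \tfrac18\leq X^n|\det g|\leq8,\qquad|x(g)-e_n^\top|\leq R^{-1/2},\\
 Z/C\leq w_1(g)\leq CZ,\qquad|w_j(g)|\leq ZR^{-1/2}\quad(j\geq2).
\end{gathered}
\end{equation}
For $F\geq0$ put $AF(g)=\EE_{h,z}F(ghz)$. Let $\mathcal N$ be the least constant such that
\begin{equation}\label{eq:norm}
 \int_{\mathcal E}(AF)^2\leq\mathcal N\int_{[G]}F^2\fa^2
\end{equation}
for every measurable $F\geq0$ on $[G]$. This constant involves neither $\pi$ nor $\tau$.

\begin{myprop}\label{prop:reduction}
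In the range \eqref{eq:X}, we have $I(T,N)\ll T^\varepsilon R^{n^2/2}\mathcal N+1$.
\end{myprop}

\subsection{Unfolding}
Fix $t\in[T/2,3T]$. Call a smooth function $\theta$ on $G$ a \emph{section} if
\begin{equation}\label{eq:section}
 \theta(vy\mathbf n(\alpha)g)=\psi(v)\,|\det y|^{\frac{n-m-1}2-it}\int_{\mr^m}e(r\alpha)\,\varphi_{g,r}(y)\,dr
 \qquad(v\in V,\ y\in M).
\end{equation}
Here $r$ is a row vector, and $\varphi_{g,r}\in\tilde\tau$ is a smooth family, compactly supported in $r\neq0$ locally uniformly in $g$. Put
\[
 \theta^\flat(g)=\int_{U_M(\mz)\bs U_M}\theta(ug)\overline{\psi(u)}\,du,
 \qquad
 \mathcal I\theta(g)=\int_{\mr^m}\theta^\flat(\mathbf n(\alpha)g)\,e(-\alpha_m)\,d\alpha.
\]
The function $\mathcal I\theta$ is left $(U,\psi)$-equivariant. Fourier inversion gives
\begin{equation}\label{eq:inversion}
 \mathcal I\theta(yg)=|\det y|^{\frac{n-m+1}2-it}\,W_{\varphi_{g,r}}(y)\qquad\text{whenever $y\in M$ has last row $r$.}
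\end{equation}
By injectivity of the Kirillov model of $\tilde\tau$, a section is determined by $\mathcal I\theta$.

Conversely, let $\omega\in C_c^\infty(B)$. Define $\phi_\omega(uab)=\psi(u)\omega(b)$, and extend it by zero outside $UB$. The function $y\mapsto\phi_\omega(yg)$ has compact support modulo $U_M$. By \cite{Jacquet}, we may therefore use \eqref{eq:inversion}, with $\phi_\omega$ on the left, to \emph{define} $\varphi_{g,r}$. Uniqueness gives
\[
 \varphi_{v\mathbf n(\alpha)g,r}=\psi(v)e(r\alpha)\varphi_{g,r},
 \qquad
 \varphi_{yg,r}(y')=|\det y|^{\frac{n-m+1}2-it}\varphi_{g,ry}(y'y).
\]
It follows that $\theta_t[\omega](g)=\int\varphi_{g,r}(1)\,dr$ is a section, and $\mathcal I\theta_t[\omega]=\phi_\omega$.

The function $x(g)$ is left $P$-invariant and equals $e_n^\top b$ at $uab$. Hence multiplying $\omega$ by a function of $e_n^\top b$ multiplies $\theta_t[\omega]$ by the same function of $x(g)$.

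Let $\|\theta\|$ denote the $L^2$ norm of $\theta$ on the part of $\Gamma_MV(\mz)\bs G$ where $1\leq|\det g|\leq2$. For a family of sections $\theta_t$, Plancherel's theorem on the center of $M$ gives
\begin{equation}\label{eq:plancherel}
 \Big\|\int\beta(t)\theta_t\,dt\Big\|^2_{L^2(\Gamma_MV(\mz)\bs G)}=c\int|\beta(t)|^2\|\theta_t\|^2\,dt.
\end{equation}
This remains true if each $\theta_t$ is multiplied by a function of $w(g)$.

\begin{mylemma}\label{lem:unfold}
We have $\|\theta_t[\omega]\|^2=cJ^{-1}\int_B|\omega|^2$. Moreover, for $f'\in\pi$ and $\Phi\in C_c^\infty(0,\infty)$,
\begin{multline*}
 \int_{\Gamma_MV(\mz)\bs G}f'(g)\,\overline{\theta_t[\omega](g)}\,\Phi(X^n|\det g|)\,dg\\
 =\frac cJ\sum_\ell\frac{\lambda_{\pi\times\tau}(\ell)}{\ell^{1/2+it}}\int_BW_{f'}(ab)\,\overline{\omega(b)}\,\Phi\Big(\frac{N\det b}\ell\Big)\,db.
\end{multline*}
\end{mylemma}

\begin{proof}
Haar measure on $G$ disintegrates into left Haar measures along the cosets $UMg$. Left Haar measure on $UM$ is $|\det y|^{-(n-m-1)}dv\,dy\,d\alpha$ in the coordinates $vy\mathbf n(\alpha)$. It is $|\det y|^{-(n-m)}dv\,d\alpha\,dy$ in the coordinates $v\mathbf n(\alpha)y$.

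Apply Plancherel's theorem in $\alpha$, followed by \eqref{eq:kirillov} for $\tilde\tau$ and \eqref{eq:inversion}. The contribution of one coset to $\|\theta_t[\omega]\|^2$ is then a constant multiple of
\[
 \int\|\varphi_{g,r}\|^2\,dr=c\int_{U_M\bs M}|\phi_\omega(yg)|^2\,|\det y|^{-(n-m)}\,dy.
\]
Here we used that $|\det y|\,dy$ is the product of $dr$ with right Haar measure on the mirabolic subgroup of $M$. Therefore $\|\theta_t[\omega]\|^2=c\int_{U\bs G}|\phi_\omega|^2$. The measure on $U\bs G$ in the coordinate $ab$ is $J^{-1}db$, which proves the first claim.

For the second claim, replace $\Phi(X^n|\det g|)$ by $|\det g|^s$ with $\mathrm{Re}(s)$ large. The integrals converge absolutely, since cusp forms decay rapidly and \eqref{eq:section} is a Schwartz function of $\alpha$. Apply \eqref{eq:JPSS} to the integral over $v$ and $y$. If $y$ has last row $r$, then $W_{f'}(y\mathbf n(\alpha)g)=e(r\alpha)W_{f'}(yg)$. The $\alpha$-integral is therefore evaluated by \eqref{eq:inversion}, and the result is
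\[
 c\,L(\pi\times\tau,\tfrac12+it+s)\int_{U\bs G}W_{f'}(g)\,\overline{\phi_\omega(g)}\,|\det g|^s\,dg.
\]
Mellin inversion finishes the proof, as $X^n\det a=N$.
\end{proof}

\subsection{Localization}
We now find where $w(g)$ lies on the bulk of a section.

\begin{mylemma}\label{lem:position}
Let $Z_t=(t/2\pi)^mR^{1-n}$. For $1\leq j\leq n$ and $\omega$ supported in $B(\rho)$, we have $w_j\cdot\theta_t[\omega]=\theta_t[\mathsf w_j\omega]$, where
\[
 \mathsf w_j=Z_t\,(b^{-1})_{j1}+\frac{ZR}T\,\mathcal D_j.
\]
Here $\mathcal D_j$ is a polynomial of degree at most $m$ in the operators $R^{-1}\partial/\partial b_{kl}$. Its coefficients are smooth functions of $b$, each of whose derivatives is bounded uniformly in $t$ and $T$.
\end{mylemma}

\begin{proof}
Let $\theta=\theta_t[\omega]$ and $\phi=\phi_\omega$, and put $F(\alpha,g)=\theta^\flat(\mathbf n(\alpha)g)$. For any function $F'$ of $(\alpha,g)$, write $\langle F'\rangle=\int F'(\alpha,g)e(-\alpha_m)\,d\alpha$. Thus $\langle F\rangle=\phi$. Since $w(vy\mathbf n(\alpha)g)=g^{-1}(e_{m+1}-\alpha)$, each $w_j\theta$ is a section, and
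\begin{equation}\label{eq:Iw}
 \mathcal I(w\theta)(g)=g^{-1}\Big(e_{m+1}\phi(g)-\sum_{k\leq m}e_k\langle\alpha_kF\rangle(g)\Big).
\end{equation}

For $j,k\leq m$, let $L_{jk}$ be left differentiation in $g$ along $E_{jk}$, and let $\partial_j=\partial/\partial\alpha_j$. Assign weights as in the Kazhdan filtration (cf.\ \cite{Kostant}):
\[
 \mathrm{wt}(L_{jk})=1+j-k,\qquad\mathrm{wt}(\alpha_k)=m+1-k,\qquad\mathrm{wt}(\partial_j)=j-m,\qquad\mathrm{wt}(t)=1.
\]
Each commutator lowers the weight by $1$.

\emph{Claim.} For every monomial $\alpha^\mu$ we have $\langle\alpha^\mu F\rangle=A_\mu\phi$, where $A_\mu$ is a polynomial of weight at most $\mathrm{wt}(\alpha^\mu)$ in $t$ and the $L_{jk}$ with $j\geq k$. For $\alpha^\mu=\alpha_1$, the coefficient of $t^m$ is $-(2\pi)^{-m}$.

Left differentiation of $\theta^\flat$ along $E_{jk}$ acts on $F$ by $\widetilde L_{jk}=L_{jk}+\alpha_k\partial_j$, which has weight $1+j-k$. The function $y\mapsto\theta^\flat(yg)$ is a Whittaker function for $\tilde\tau\otimes|\det|^{(n-m-1)/2-it}$. Consequently
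\begin{align}
 \widetilde L_{jk}F&=2\pi i\,\delta_{k,j+1}F&&(j<k),\label{eq:equivariance}\\
 \sum_{j_1,\dots,j_d}\widetilde L_{j_1j_2}\widetilde L_{j_2j_3}\cdots\widetilde L_{j_dj_1}F&=\chi_d(t)F&&(1\leq d\leq m).\label{eq:casimir}
\end{align}
The operators in \eqref{eq:casimir} are the Casimir operators, and $\chi_d$ is a polynomial with leading term $m(-it)^d$.

We process \eqref{eq:casimir} in three steps.
\begin{enumerate}
\item Commute the factors $\widetilde L_{jk}$ with $j<k$ to the right, and remove them using \eqref{eq:equivariance}.
\item Multiply on the left by a monomial $\alpha^\nu$, and substitute $\widetilde L_{jk}=L_{jk}+\alpha_k\partial_j$.
\item Commute each $\partial_j$ to the left, and apply $\langle\cdot\rangle$, using $\langle\partial_jF'\rangle=2\pi i\,\delta_{jm}\langle F'\rangle$.
\end{enumerate}
None of these steps raises the weight beyond $\mathrm{wt}(\alpha^\nu)+d$. We obtain
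\begin{equation}\label{eq:recursion}
 \chi_d(t)\langle\alpha^\nu F\rangle=\big\langle\alpha^\nu\tr(\mathcal M^d)F\big\rangle+\dots,
 \qquad
 \mathcal M=2\pi i\Big(\sum_{j<m}E_{j,j+1}+\sum_{k\leq m}\alpha_kE_{mk}\Big),
\end{equation}
where $\mathcal M$ is an $m\times m$ matrix. Each omitted term is a monomial in the $L_{jk}$ with $j\geq k$, applied to some $\langle\alpha^{\mu}F\rangle$. Its total weight is at most $\mathrm{wt}(\alpha^\nu)+d$, and $\mathrm{wt}(\alpha^{\mu})$ is strictly smaller than this.

Now $\tr(\mathcal M^d)$ equals $d(2\pi i)^d\alpha_{m+1-d}$ plus monomials of weight $d$ with at least two factors. We may thus solve \eqref{eq:recursion} for $\langle\alpha^\nu\alpha_{m+1-d}F\rangle$. This proves the first part of the claim, by induction on the weight and, for fixed weight, by descending induction on the number of factors.

The same recursion identifies the coefficient of $t^{\mathrm{wt}(\alpha^\mu)}$ in $A_\mu$. It is the value of $\alpha^\mu$ at the unique point where $\tr(\mathcal M^d)=m(-i)^d$ for all $d\leq m$. At that point every eigenvalue of $\mathcal M$ is $-i$. Since $\det\mathcal M=(-1)^{m-1}(2\pi i)^m\alpha_1$, we get $\alpha_1=-(2\pi)^{-m}$. The claim follows.

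By the claim, \eqref{eq:Iw} is supported in the support of $\phi$, so it is enough to evaluate it at $g=ab$. There $g^{-1}e_k=R^{k-n}b^{-1}e_k$. For $j\geq k$, the operator $L_{jk}$ acts on $\omega$ as $R^{1+j-k}$ times a linear form in the $R^{-1}\partial/\partial b$. Hence a term of \eqref{eq:Iw} containing $e_k$ and $t^d$ is an operator of the stated type, multiplied by a factor
\[
 \ll R^{k-n}\,T^d\,R^{m+1-k-d}=Z(R/T)^{m-d}.
\]
The value $d=m$ occurs only for $k=1$, and it contributes $Z_tb^{-1}e_1$.
\end{proof}

Call $\omega$ \emph{admissible} if it is supported in $B(\rho)$ and its derivatives of order $k$ are $O_k(R^k)$. We allow $\omega$ to depend on $t$. Fix a continuous function $\beta$ on $[T/2,3T]$ with $\|\beta\|_2=1$, and put
\[
 \Theta[\omega]=\mathcal P\int_{T/2}^{3T}\beta(t)\,\theta_t[\omega]\,dt,
 \qquad\mathcal V=J^{-1}\rho^{n(n+1)/2}.
\]
Lemmas \ref{lem:bessel}, \ref{lem:unfold} and \ref{lem:position}, together with \eqref{eq:plancherel}, show that for admissible $\omega$,
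\begin{equation}\label{eq:Theta}
 \|\Theta[\omega]\|^2_{L^2(\Gamma_Q\bs G)}\ll\mathcal V,
 \qquad w_j\,\Theta[\omega]=\Theta[\mathsf w_j\omega].
\end{equation}
Fix a smooth function $0\leq\Phi\leq1$, supported in $[1/8,8]$ and equal to $1$ on $[1/4,4]$.

\begin{mylemma}\label{lem:tail}
For admissible $\omega$ and every $K>0$, uniformly in $h$ and $z$,
\[
 \int_{(\Gamma_Q\bs G)\setminus\mathcal E}\big|f(ghz)\,\Theta[\omega](g)\big|\,\Phi(X^n|\det g|)\,dg\ll_KT^{-K}.
\]
\end{mylemma}

\begin{proof}
The first two conditions in \eqref{eq:E} hold on the support of the integrand. Let $d(g)$ be the distance from $w(g)$ to the segment $\{Z_te_1:T/2\leq t\leq3T\}$, divided by $Z\rho$. If one of the other two conditions fails, then $d(g)\geq T^{\varepsilon_0}$.

Because $\rho\geq1/R\geq R/T$, the operators $(\mathsf w_j-Z_t\delta_{j1})/(Z\rho)$ preserve admissibility. Hence $\|d^k\theta_t[\omega]\|^2\ll_k\mathcal V$ for every $k$. By \eqref{eq:plancherel}, also $\|d^k\Theta[\omega]\|^2\ll_k\mathcal V$.

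Consider the part of the support where $Y\leq d(g)\leq2Y$. Folding onto $\Gamma\bs G$ and using \eqref{eq:ball} and Lemma \ref{lem:fnorm}, we see that $f(ghz)$ has $L^2$ norm at most $(TY)^{O(1)}$ there. Apply Cauchy's inequality with $k$ large, and sum over dyadic $Y\geq T^{\varepsilon_0}$.
\end{proof}

\subsection{A maximal inequality}
Let $\omega_0(b)=\Omega_0((b-1)/\rho)$, where $\Omega_0\geq0$ is a fixed nonzero smooth function supported in the unit ball. For a row vector $\eta$ with first entry $0$, put
\[
 \Theta_\eta=\Theta[e(R\eta\mathbf v)\,\omega_0].
\]
The next lemma says that $|\Theta_\eta|$ hardly depends on $\eta$.

\begin{mylemma}\label{lem:maximal}
If $\eta$ ranges over a fixed ball, then $\int_{\mathcal E}\sup_\eta|\Theta_\eta|^2\ll\mathcal V$.
\end{mylemma}

\begin{proof}
Let $\omega$ be admissible and independent of $\eta$, and let $j\geq2$. By \eqref{eq:Theta}, on $\mathcal E$ we have
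\[
 \frac\partial{\partial\eta_j}\Big\{e\Big(-\frac{R\eta w}{w_1}\Big)\Theta[e(R\eta\mathbf v)\omega]\Big\}
 =\frac{2\pi iR}{w_1}\,e\Big(-\frac{R\eta w}{w_1}\Big)\,\Theta\big[(\mathsf w_1\mathbf v_j-\mathsf w_j)\,e(R\eta\mathbf v)\omega\big].
\]
The main terms from Lemma \ref{lem:position} cancel, because $(b^{-1})_{11}\mathbf v_j=(b^{-1})_{j1}$. Thus
\[
 (\mathsf w_1\mathbf v_j-\mathsf w_j)\,e(R\eta\mathbf v)\omega=\frac{ZR}T\,e(R\eta\mathbf v)\,\omega',
\]
where $\omega'$ is a polynomial in $\eta$ with admissible coefficients. The resulting factor $ZR^2/(Tw_1)$ is independent of $\eta$, and it is bounded on $\mathcal E$ since $R^2\leq T$.

By iteration and \eqref{eq:Theta}, every $\eta$-derivative of $e(-R\eta w/w_1)\Theta_\eta$ has norm $O(\mathcal V^{1/2})$ in $L^2(\mathcal E)$. The Sobolev inequality in $\eta$ gives the lemma.
\end{proof}

\subsection{Reduction to the norm}

\begin{proof}[Proof of Proposition \ref{prop:reduction}]
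Apply Lemma \ref{lem:unfold} with $f'(g)=f(ghz)$ and
\[
 \omega(b)=\omega_h(b)=e\big(R\eta_h\mathbf v(b)+Re_n^\top(b-1)\vartheta_h\big)\,\omega_0(b).
\]
Integrate against $\overline{\beta(t)}$, and average over $h$ and $z$. The factor involving $\vartheta_h$ is a function of $e_n^\top b$, so $|\Theta[\omega_h]|=|\Theta_{\eta_h}|$. By the definition of $\mathcal P$,
\begin{equation}\label{eq:period}
 \Big|\int\overline{\beta(t)}\,S_{\Omega_1}(t)\,dt\Big|
 \ll\frac1{\mathcal V}\,\EE_{h,z}\int_{\Gamma_Q\bs G}\big|f(ghz)\,\Theta_{\eta_h}(g)\big|\,\Phi(X^n|\det g|)\,dg,
\end{equation}
where
\[
 \Omega_1(y)=\frac1{J\mathcal V}\,\EE_{h,z}\int_BW_f(abhz)\,\overline{\omega_h(b)}\,\Phi\Big(\frac{\det b}y\Big)\,db.
\]
The function $\Omega_1$ does not depend on $\beta$ or $t$. By Lemma \ref{lem:whittaker} it is bounded and supported on $y\asymp1$, and on $[1,2]$ it equals a constant of absolute value $\asymp1$.

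Lemma \ref{lem:tail} lets us restrict \eqref{eq:period} to $\mathcal E$, with an error $O(1)$. We then replace $|\Theta_{\eta_h}|$ by $\sup_\eta|\Theta_\eta|$, so that the average over $h$ and $z$ falls on $|f|$ alone. By Cauchy's inequality, \eqref{eq:norm}, and Lemmas \ref{lem:maximal} and \ref{lem:fnorm}, the square of \eqref{eq:period} is
\[
 \ll\frac1{\mathcal V}\int_{\mathcal E}(A|f|)^2+1
 \ll\frac{T^\varepsilon\mathcal N}{\mathcal VJ\rho^{n(n-1)/2}}+1
 =T^\varepsilon\rho^{-n^2}\mathcal N+1.
\]
As $\beta$ is arbitrary, the same bound holds for $\int_{T/2}^{3T}|S_{\Omega_1}|^2$.

Finally, $\Omega$ is a bounded constant multiple of $\Omega\Omega_1$. Mellin inversion of $\Omega$ therefore expresses $S_\Omega$ as the convolution of $S_{\Omega_1}$ with a rapidly decreasing function. This proves the proposition.
\end{proof}

\subsection{Norm bound and deduction of Theorem \ref{thm:main}}

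\begin{mytheo}\label{thm:norm}
In the range \eqref{eq:X}, we have $\mathcal N\ll T^\varepsilon R^{-n/2}Z^2$.
\end{mytheo}

Inserting this into Proposition \ref{prop:reduction} gives $I(T,N)\ll T^\varepsilon R^{n(n-1)/2}Z^2=T^\varepsilon DZ^2$. This is \eqref{eq:goal}, so Theorem \ref{thm:main} follows from Theorem \ref{thm:norm}.

\section{Bounding the norm: proof of Theorem \ref{thm:norm}}

\subsection{Schur's test}
Define a function on $\Gamma\bs G$ by
\[
 \nu(g)=\EE_{h,z}\,\#\{\gamma\in\Gamma_Q\bs\Gamma:\gamma gz^{-1}h^{-1}\in\mathcal E\}.
\]
It is supported on $|\det g|\asymp X^{-n}$, and $\int_{\mathcal E}AF'=\int_{\Gamma\bs G}F'\nu$ for all $F'\geq0$ on $\Gamma\bs G$. In particular, the set where $\nu=0$ may be ignored. Cauchy's inequality gives
\[
 (AF)^2\leq A(F^2\fa^2/\nu)\cdot A(\nu/\fa^2).
\]
Integrating over $\mathcal E$ and using $\fa(ghz)\asymp\fa(g)$, we obtain
\begin{equation}\label{eq:schur}
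 \mathcal N\ll\sup_{g\in\mathcal E}\fa(g)^{-2}A\nu(g).
\end{equation}

For a row vector $x$, let $z(x)$ be the unique polynomial in $\xi$ with last row $x$. The map $x\mapsto z(x)$ is a linear isomorphism onto the space of such polynomials. For a column vector $w$, write $[w]=(w_2/w_1,\dots,w_n/w_1)$. For $x$ near $e_n^\top$ and $h$ near $1$, put
\[
 \Psi(x,h)=[h\,z(xh)^{-1}e_1].
\]
This is a fixed real analytic map, independent of $T$.

Fix $g\in\mathcal E$. Then $A\nu(g)$ is the average over $h,z,h',z'$ of the number of cosets $\gamma$ with $\gamma ghzz'^{-1}h'^{-1}\in\mathcal E$. Each coset is determined by the pair
\[
 (x,w)=(x(\gamma g),w(\gamma g))\in\mz^ng\times g^{-1}\mz^n.
\]
The matrix $h'$ fixes $e_n^\top$ and $e_1$. The conditions \eqref{eq:E} therefore imply
\begin{gather}
 z'z^{-1}=z(xh)+O(R^{-1/2}),\label{eq:zcondition}\\
 w_1\asymp Z,\qquad[w]=\Psi(x,h)+O(R^{-1/2}).\label{eq:wcondition}
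\end{gather}
They also confine $x$ to a small fixed ball about $e_n^\top$. For given $x$ and $h$, condition \eqref{eq:zcondition} has probability $O(R^{-n/2})$. Hence
\begin{equation}\label{eq:count}
 A\nu(g)\ll R^{-n/2}\mathcal K,
 \qquad
 \mathcal K=\sum_{x}\int\#\{w\in g^{-1}\mz^n:\eqref{eq:wcondition}\text{ holds}\}\,dh,
\end{equation}
where $x$ runs over the points of $\mz^ng$ in that ball.

\subsection{The derivative of $\Psi$}
Let $s_1\geq s_2\geq\dots$ be the singular values of the derivative $\partial_h\Psi(x,h)$, and put
\[
 \mathcal G(x,h)=\prod_j(1+Xs_j).
\]
The $s_j$ are bounded Lipschitz functions. So $\mathcal G$ changes by at most a bounded factor when $(x,h)$ moves by $O(1/X)$.

\begin{mylemma}\label{lem:bezout}
Over a small fixed neighborhood of $(e_n^\top,1)$,
\[
 \iint\mathcal G(x,h)^{-2}\,dx\,dh\ll X^{-(n-3)+\varepsilon}.
\]
\end{mylemma}

\begin{proof}
Write $z=z(xh)=\sum z_l\xi^l$ and $z^{-1}=\sum z_l^*\xi^l$, with $z_l=z_l^*=0$ for $l\geq n$. For $h'$ near $1$,
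\[
 \Psi(x,hh')=\big[hz^{-1}\cdot zh'\,z(xhh')^{-1}e_1\big].
\]
Up to bounded linear maps with bounded inverses, $\partial_h\Psi$ is therefore the derivative of $h'\mapsto[zh'\,z(xhh')^{-1}e_1]$ at $h'=1$.

Differentiate in the direction $(\xi^\top)^k$. We have $\xi^le_1=e_{l+1}$ and $e_n^\top\xi^l=e_{n-l}^\top$. Hence the derivative of $z(xhh')$ is $\sum_lz_{l+k}\xi^l$, while $(\xi^\top)^kz^{-1}e_1=\sum_lz^*_{l+k}e_{l+1}$. The derivative in question is thus the matrix
\[
 \mathcal B_{jk}=\sum_{l=0}^j\big(z_lz^*_{j+k-l}-z_l^*z_{j+k-l}\big),
 \qquad1\leq j\leq n-1,\quad2\leq k\leq n-1.
\]
It is unchanged when $z$ is multiplied by a scalar, so we normalize $z_0=1$. Then $z_l^*+z_l$ is a polynomial in $z_1,\dots,z_{l-1}$. Consequently
\begin{equation}\label{eq:hankel}
 \mathcal B_{jk}=-2z_{j+k}+(\text{a polynomial in }z_1,\dots,z_{j+k-1})\qquad(j+k\leq n-1).
\end{equation}

Let $d=\lfloor(n-2)/2\rfloor$ and $d'=\lfloor(n-3)/2\rfloor$, so that $d+d'=n-3$. Let $\Delta$ be the minor of $\mathcal B$ with rows $1,\dots,d$ and columns $2,\dots,d+1$. Let $\Delta'$ be the minor with rows $1,\dots,d'$ and columns $3,\dots,d'+2$.

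By \eqref{eq:hankel}, the variable of largest index in either minor occurs only in the lower right entry, and it occurs linearly. By induction on the size, the leading monomials are $z_3z_5\cdots z_{2d+1}$ and $z_4z_6\cdots z_{2d'+2}$. The leading monomial of $\Delta\Delta'$ is therefore $z_3z_4\cdots z_{n-1}$, which is squarefree.

We have $\mathcal G\geq X^ds_1\cdots s_d\gg X^d|\Delta|$, and likewise $\mathcal G\gg X^{d'}|\Delta'|$. Since also $\mathcal G\geq1$,
\[
 \mathcal G^{-2}\ll\big(X^{n-3}|\Delta\Delta'|\big)^{-1+\varepsilon}.
\]
For each $h$, change variables from $x$ to $z(xh)$, and apply Lemma \ref{lem:monomial}.
\end{proof}

\subsection{Final steps}
Put $Y=\max(X,Z/X)$. From \eqref{eq:X} and $R=Z^3$ we get
\begin{equation}\label{eq:Y}
 R^{-1/2}\ll Y^{-1},\qquad YR^{-1/2}\ll T^\varepsilon X^{-2},\qquad YX^3\ll T^\varepsilon Z^2.
\end{equation}
Fix $x$, and cover the range of $h$ by disjoint cubes of side $c_0/Y$, with $c_0$ a small constant. Consider one cube, with center $h_0$. Evaluate $\mathcal G$ and the $s_j$ at $(x,h_0)$.

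We first count the vectors $w$ that satisfy \eqref{eq:wcondition} somewhere on the cube. They lie in a tube of length $O(Z)$ and radius $O(Z/Y)$, which is covered by $O(Y)$ balls of radius $X$. The lattice $g^{-1}\mz^n$ has covolume $\asymp X^n$. By \eqref{eq:ball}, there are $O(\fa(g)Y)$ such vectors.

Next fix one of them, and let $r$ be the number of singular values that are at least $1/X$. Choose orthonormal coordinates in the source and the target in which $\partial_h\Psi(x,h_0)$ is diagonal. Freeze all but the first $r$ source coordinates, and consider the map $(\Psi_1/s_1,\dots,\Psi_r/s_r)$ on the resulting slice of the cube.

The derivative of this map is $1+O(c_0X/Y)=1+O(c_0)$, and the slice is convex. The map is therefore bi-Lipschitz. It follows that \eqref{eq:wcondition} holds on a subset of the slice of measure $\ll\prod_{j\leq r}R^{-1/2}/s_j$. As a proportion of the cube, this gives
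\[
 \ll\prod_{j\leq r}\frac{YR^{-1/2}}{s_j}
 \ll T^\varepsilon\prod_{j\leq r}\frac1{(Xs_j)^2}
 \ll T^\varepsilon\,\mathcal G(x,h_0)^{-2},
\]
by \eqref{eq:Y} and $s_j\ll1$.

Now sum over the cubes and over $x$. By \eqref{eq:ball}, each ball of radius $1/X$ contains $O(\fa(g))$ points of $\mz^ng$, and $\mathcal G$ is essentially constant at that scale. Lemma \ref{lem:bezout} and \eqref{eq:Y} give
\[
 \mathcal K\ll T^\varepsilon\fa(g)^2\,YX^n\iint\mathcal G^{-2}\,dx\,dh
 \ll T^\varepsilon\fa(g)^2\,YX^3\ll T^\varepsilon\fa(g)^2Z^2.
\]
Together with \eqref{eq:schur} and \eqref{eq:count}, this proves Theorem \ref{thm:norm}. \qed

\section{Proof of Theorem \ref{thm:shifted}}
Define
\[
 \widetilde\Omega(s_1,s_2)=\int_0^\infty\!\!\int_0^\infty\Omega\Big(\frac{y_1}N,\frac{y_2-y_1}H\Big)y_1^{s_1-1}y_2^{s_2-1}\,dy_1\,dy_2.
\]
In the variables $\log y_1$ and $\log(y_2/y_1)$, the weight is supported and smooth at the scales $1$ and $H/N$ respectively. Integration by parts gives, for every $K$,
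\[
 \widetilde\Omega(\tfrac12+it_1,\tfrac12+it_2)\ll_KH\,(1+|t_1+t_2|)^{-K}\Big(1+\frac{H|t_2|}N\Big)^{-K}.
\]
Both $L$-functions are entire. By Mellin inversion and a shift of contours, the sum in Theorem \ref{thm:shifted} equals
\[
 \frac1{4\pi^2}\iint L(\pi,\tfrac12+it_1)\,L(\pi',\tfrac12+it_2)\,\widetilde\Omega(\tfrac12+it_1,\tfrac12+it_2)\,dt_1\,dt_2.
\]
By the AM-GM inequality, this is
\[
 \ll H\int\big(|L(\pi,\tfrac12+it)|^2+|L(\pi',\tfrac12+it)|^2\big)\Big(1+\frac{H|t|}N\Big)^{-K}dt.
\]
The case $m=1$ of Theorem \ref{thm:main} gives the stated bound. \qed

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{coro:sub}]
We have $|S_\Omega(t)|^2\ll\int_t^{t+1}(|S_\Omega|^2+|S_\Omega'|^2)$. The derivative $S_\Omega'$ is a combination of two sums of the same type, with coefficients $O(\log T)$. Thus \eqref{eq:goal} gives $S_\Omega(t)\ll T^{\kappa/2+\varepsilon}$ for $t\asymp T$. The approximate functional equation completes the proof.
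\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:RS}]
It suffices to treat the range $x/2<k\ell\leq x$. Smooth both endpoints over intervals of length $x/T$. By the assumed bound on the coefficients, this costs $O(x^{1+\varepsilon}/T)$.

The generating series is $\zeta(s)L(\pi\times\tau,s)$. Move the contour to $\mathrm{Re}(s)=1/2$, collecting the main term at $s=1$. On the new line the Mellin transform of the weight is $\ll x^{1/2}|s|^{-1}(1+|s|/T)^{-K}$. Cauchy's inequality, \eqref{eq:main} and the second moment of $\zeta$ bound the integral by $x^{1/2}T^{(\kappa-1)/2+\varepsilon}$. The choice $T=x^{1/(\kappa+1)}$ gives the result.
\end{proof}

\end{document}
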